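\documentclass{amsart}

\title[$K$-theory of local fields and truncated polynomial algebras]{On the algebraic $K$-theory of local fields and their truncated polynomial algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\makeatletter
\let\c@equation\c@theorem
\makeatother
\numberwithin{equation}{section}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\sma}{\wedge}
\newcommand{\Hom}{\textnormal{Hom}}
\newcommand{\Ext}{\textnormal{Ext}}
\newcommand{\Gal}{\textnormal{Gal}}
\newcommand{\hofib}{\textnormal{hofib}}
\newcommand{\TC}{\textnormal{TC}}
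\newcommand{\THH}{\textnormal{THH}}
\newcommand{\HC}{\textnormal{HC}}

\begin{document}

\begin{abstract}
We study the uncompleted algebraic $K$-groups of a finite extension $F$ of $\bQ_p$. We show that for every $i\geq 1$ the group $K_{2i}(F)$ is the direct sum of a cyclic group of order $w_i(F)$ and a uniquely divisible group. For $i=1$ this is a theorem of Merkurjev, and for larger $i$ it settles a problem recorded by Weibel and by Morrow. We deduce Morrow's singular Gersten conjecture, in all degrees, for $p$-adic orders and for truncated polynomial algebras in several variables over them.

In each case we show that the $p$-adic $K$-groups are generated by classes defined over a number field. The classes are found in a relative term, which is built from layers that can be understood one at a time.
\end{abstract}

\maketitle

\section{Introduction}
The $p$-adically completed $K$-groups of a finite extension $F$ of $\bQ_p$ have been known for more than twenty years, by work of Hesselholt and Madsen \cite{HeMa03} for $p$ odd and of Rognes and Weibel \cite{RoWe00} for $p=2$. In this paper we pass from their answer to the groups $K_q(F)$ themselves. Throughout, $w_i(F)$ denotes the order of the finite cyclic group $H^0(F,\bQ/\bZ(i))$ for $i \geq 1$, and $w_i^{(\ell)}(F)$ denotes its $\ell$-part.

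With $d=[F:\bQ_p]$, the completed groups are
\[
K_{2i}(F;\bZ_p)\cong \bZ/w_i^{(p)}(F) \qquad (i \geq 1)
\]
and
\[
K_{2i-1}(F;\bZ_p)\cong \bZ_p^{d}\oplus \bZ/w_i^{(p)}(F) \qquad (i\geq 2).
\]
These formulas do not determine even the torsion in $K_*(F)$. Each of the $d$ copies of $\bZ_p$ might arise from an element of infinite order in $K_{2i-1}(F)$, or else from a subgroup $\bZ/p^\infty$ of $K_{2i-2}(F)$. Weibel records this as an open problem in \cite[\S VI.7]{We13}. Morrow \cite{Mo14} meets the same problem as the obstacle to extending his results on one-dimensional rings to mixed characteristic.

In degree $2$ the answer is classical. Moore \cite{Mo68} showed that $K_2(F)$ is the sum of the group of roots of unity in $F$ and a divisible group. Tate conjectured that the divisible group is torsion-free, and Merkurjev \cite{Me83} proved it. We prove the corresponding statement in every degree.

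\begin{theorem}\label{t:main}
Let $F$ be an extension of $\bQ_p$ of finite degree $d$.
\begin{enumerate}
\item For $i\geq 1$ we have
\[
K_{2i}(F)\cong \bZ/w_i(F)\oplus U_i,
\]
where $U_i$ is uniquely divisible.
\item For $i\geq 2$ we have
\[
K_{2i-1}(F)\cong \bZ/w_i(F)\oplus N_i,
\]
where $N_i$ is a torsion-free $\bZ_{(p)}$-module and $\dim_{\bF_p}N_i/pN_i=d$.
\end{enumerate}
\end{theorem}

The new assertions are that $U_i$ has no $p$-torsion and, equivalently, that $N_{i+1}/pN_{i+1}$ has the full dimension $d$. We do not determine the dimension of $U_i$ over $\bQ$. The theorem follows from the next result, which says that a single number field accounts for all of the odd $p$-adic $K$-groups at once.

\begin{theorem}\label{t:global}
Suppose $F$ is a finite extension of $\bQ_p$ containing the $2p$-th roots of unity. Then there is a number field $L\subset F$ such that
\[
K_{2i-1}(L)\otimes\bZ_p\to K_{2i-1}(F;\bZ_p)
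\]
is surjective for all $i\geq 2$.
\end{theorem}

We then turn to singular rings. By a \emph{$p$-adic order} we mean a reduced commutative $\bZ_p$-algebra $R$ which is free of finite rank as a $\bZ_p$-module. Let
\[
A=R[x_1,\ldots,x_n]/(x_1^{a_1},\ldots,x_n^{a_n}),
\]
and for $n\geq 1$ let $\widetilde{K}(A)$ be the multi-relative $K$-theory of $A$ with respect to the ideals $(x_1),\ldots,(x_n)$. Angeltveit, Gerhardt, Hill and Lindenstrauss \cite{AGHL} studied this spectrum with a perfect field or $\bZ$ in place of $R$. Their decomposition of it gives the following.

\begin{theorem}\label{t:trunc}
Suppose $R$ is a $p$-adic order of rank $d$ and $n\geq 1$. Then $\widetilde{K}_q(A)$ is the direct sum of a finite $p$-group and a torsion-free $\bZ_{(p)}$-module $\widetilde{N}_q$, and
\[
\sum_q \dim_{\bF_p}(\widetilde{N}_q/p\widetilde{N}_q)\,t^q= d\,\frac{t(1+t)^{n-1}}{(1-t^2)^n}\prod_{j=1}^n(a_j-1).
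\]
\end{theorem}

Morrow conjectured in \cite{Mo15} that the $K$-groups of a one-dimensional complete local ring are detected on the punctured spectrum together with the infinitesimal neighborhoods of the closed point. He proved this for reduced rings containing a field, and for $p$-adic orders in odd degrees and in degree $2$ \cite{Mo14,Mo15}. The results above supply the remaining degrees for $p$-adic orders, and allow nilpotent variables as well.

\begin{theorem}\label{t:gersten}
Suppose $R$ is a $p$-adic order, $n\geq 0$ and $q\geq 1$. Then the torsion subgroup of $K_q(A)$ is finite, and the image of $K_q(A)$ in $\lim_r K_q(A/p^r)$ is dense. For $r$ sufficiently large, the map
\[
K_q(A)\to K_q(A/p^r)\oplus K_q(A[1/p])
\]
is injective.
\end{theorem}

In \cite{AGHL} one discards everything except an iterated homotopy fiber, and then cuts that relative term into standard pieces. For Theorem~\ref{t:trunc} we use their cube of spaces directly. For Theorem~\ref{t:global} there is also a relative term, and the tools are arithmetic. The relative term is the fiber of the transfer for a cyclic extension $L/E$ of degree $p$. Its coefficient ring is $\bZ_p[\zeta_p]$, a lift of the truncated polynomial algebra $\bF_p[x]/(x^{p-1})$, and everything is decided on a single layer. On that layer the obstruction to surjectivity depends on the ramification of $L/E$, which we are free to choose.

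The comparison of global and local $K$-groups by means of duality goes back to Soul\'e \cite{So81}. Killing a dual Selmer group with auxiliary primes is a familiar device from the theory of Galois deformations \cite{Ra99}. The form of it that we use, in which a twist by a character of order $p$ changes the local conditions but not the residual module, is due to Mazur and Rubin \cite{MaRu10,MaRu18}.

\subsection{Organization}
In \S\ref{s:kummer} we construct the Kummer class that defines $L/E$. That section uses only class field theory. In \S\ref{s:relative} we compute with the relative term and prove the analogue of Theorem~\ref{t:global} in Galois cohomology. The facts we need about completions and about the $K$-theory of fields are collected in \S\ref{s:completion}. We prove Theorems~\ref{t:global} and \ref{t:main} in \S\ref{s:local}, and Theorems~\ref{t:trunc} and \ref{t:gersten} in \S\ref{s:truncated}.

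\section{Kummer classes}\label{s:kummer}
In this section $E$ is a number field containing the $2p$-th roots of unity. It is totally imaginary, so $[E:\bQ]=2r_2$. We fix a primitive $p$-th root of unity in $E$ and use it to identify $\mu_p$ with $\bF_p$. Our goal is an element $b\in E^\times$ which is a $p$-th power at one given place, and which is determined by its classes at the other relevant places.

\subsection{Classical facts}
For a finite place $w$, let $V_w=E_w^\times/(E_w^\times)^p$, written additively. Its dimension over $\bF_p$ is $2$ if $w\nmid p$, and $2+[E_w:\bQ_p]$ if $w\mid p$. The Hilbert symbol $(-,-)_w$ is a perfect pairing on $V_w$, and it vanishes on pairs of units if $w\nmid p$. As there are no real places, the reciprocity law reads
\begin{equation}\label{eq:reciprocity}
\sum_{w\text{ finite}}(a,a')_w=0\qquad\text{for }a,a'\in E^\times.
\end{equation}

Choose a finite set $S_0$ of finite places, containing those above $p$, such that the ring of $S_0$-integers $\cO_{S_0}$ is a principal ideal domain. Let $s=|S_0|$ and put
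\[
V=\bigoplus_{w\in S_0}V_w,\qquad U=\cO_{S_0}^\times/(\cO_{S_0}^\times)^p.
\]
The sum of the Hilbert symbols is a perfect pairing $\langle-,-\rangle$ on $V$. The formulas above and Dirichlet's unit theorem give
\begin{equation}\label{eq:dims}
\dim V=2s+2r_2,\qquad \dim U=s+r_2.
\end{equation}

The map $U\to V$ is injective. Indeed, if $u$ is in the kernel then $E(u^{1/p})/E$ is an unramified abelian extension in which every place of $S_0$ splits. Such an extension is trivial, because $\cO_{S_0}$ has trivial class group. We will regard $U$ as a subspace of $V$.

\begin{lemma}\label{l:primes}
For every $x\in V$ there are infinitely many prime ideals of $\cO_{S_0}$ having a generator whose image in $V$ is $x$.
\end{lemma}

\begin{proof}
Let $J$ be the id\`ele group of $E$, and consider the open subgroup
\[
N=\prod_{w\in S_0}(E_w^\times)^p\times\prod_{w\notin S_0}\cO_w^\times\times\prod_{w\mid\infty}E_w^\times .
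\]
The group $J/E^\times N$ is finite. By class field theory and Chebotarev's theorem, each of its elements is the class of a uniformizer $\varpi_\fq$ at $\fq$ for infinitely many primes $\fq\notin S_0$. Lift $x$ to an id\`ele $\tilde{x}$ supported on $S_0$, and choose $\fq$ so that $\varpi_\fq\tilde{x}\in\lambda N$ for some $\lambda\in E^\times$. Then $\lambda$ generates $\fq$ and has image $x$ in $V$.
\end{proof}

\subsection{The class $b$}
We can now make the choice on which the rest of the argument depends.

\begin{proposition}\label{p:kummer}
Let $v$ be a place above $p$, let $d=[E_v:\bQ_p]$, and suppose $r_2\geq d+1$. Then there is a finite set of finite places $S\supset S_0$ and an element $b\in\cO_S^\times$ with the following properties.
\begin{enumerate}
\item The class of $b$ in $V_v$ is zero.
\item The class of $b$ in $V_w$ is nonzero for every $w\in S-\{v\}$, and $S \neq \{v\}$.
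\item Suppose $a\in\cO_S^\times$, and the class of $a$ in $V_w$ is a multiple of the class of $b$ for every $w\in S-\{v\}$. Then $a\in b^{\bZ}\cdot(\cO_S^\times)^p$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $\beta=(\beta_w)\in V$ with $\beta_v=0$ and $\beta_w\neq0$ for $w\neq v$. Let
\[
Y=V_v\oplus\bigoplus_{w\in S_0-\{v\}}\bF_p\beta_w,\qquad X=U\cap Y,\qquad h=\dim X.
\]
We have $\dim Y=d+s+1$, so Equation~\ref{eq:dims} gives
\[
\dim V/(U+Y)=r_2-d-1+h\geq h.
\]
Let $X^\perp$ be the set of $y\in V$ with $\langle u,y\rangle=0$ for all $u\in X$. It has codimension $h$.

We claim that there are $x_1,\ldots,x_h\in V$ which are linearly independent modulo $U+Y$ and also linearly independent modulo $X^\perp$. If $x_1,\ldots,x_j$ have been chosen and $j<h$, then their span together with $U+Y$ is a proper subspace of $V$, and so is their span together with $X^\perp$. No group is the union of two proper subgroups, so we can choose $x_{j+1}$ outside both. This proves the claim.

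Put $x_0=\beta-(x_1+\cdots+x_h)$. By Lemma~\ref{l:primes} there are distinct primes $\fq_0,\ldots,\fq_h$ of $\cO_{S_0}$ with generators $\lambda_0,\ldots,\lambda_h$ such that $\lambda_j$ has image $x_j$ in $V$. Define
\[
S=S_0\cup\{\fq_0,\ldots,\fq_h\},\qquad b=\lambda_0\lambda_1\cdots\lambda_h.
\]
The image of $b$ in $V$ is $\beta$, and $b$ has valuation $1$ at each $\fq_j$. This gives (1) and (2).

Let $a$ be as in (3). After multiplying by a power of $b$ we can write
\[
a=u\lambda_1^{n_1}\cdots\lambda_h^{n_h},\qquad u\in\cO_{S_0}^\times .
\]
The image of $a$ in $V$ lies in $Y$, so $\sum n_jx_j\in U+Y$. Hence $p$ divides every $n_j$. We may therefore assume that $a=u$, and then the class of $u$ lies in $X$.

At $\fq_j$ the element $u$ is a unit, and its class in $V_{\fq_j}$ is a multiple of the class of the uniformizer $b$. So that class is zero, and $(u,\lambda_j)_{\fq_j}=0$. At the other places outside $S_0$, both $u$ and $\lambda_j$ are units. Equation~\ref{eq:reciprocity} now shows that $\langle u,x_j\rangle=0$ for $1\leq j\leq h$. These $x_j$ span $V/X^\perp$, so $u$ pairs trivially with all of $V$. Thus the class of $u$ in $U\subset V$ is zero, which proves (3).
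\end{proof}

\section{The relative term}\label{s:relative}
Now let $F$ be an extension of $\bQ_p$ of finite degree $d$ containing the $2p$-th roots of unity. By Krasner's lemma, $F$ contains a dense number field. It also contains number fields of arbitrarily large degree, since every rational integer congruent to $1$ modulo $8p$ is a square in $F$. So we can choose a dense number field $E\subset F$ which contains the $2p$-th roots of unity and has $r_2\geq d+1$. Let $v$ be the place of $E$ with $E_v=F$ defined by the inclusion.

Take $S$ and $b$ as in Proposition~\ref{p:kummer}, and let
\[
L=E(b^{1/p}).
\]
This is a cyclic extension of $E$ of degree $p$ by (2), and $L\subset F$ by (1).

Let $G_S$ be the Galois group of the maximal extension of $E$ unramified outside $S$. The ring $\cO_S$ is a principal ideal domain in which $p$ is invertible. Kummer theory therefore gives an isomorphism
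\begin{equation}\label{eq:kummer}
\cO_S^\times/(\cO_S^\times)^p\cong H^1(G_S,\bF_p),
\end{equation}
compatible with the local isomorphisms $V_w\cong H^1(E_w,\bF_p)$. We write $c:G_S\to\bF_p$ for the character corresponding to $b$.

Let $\Lambda=\bZ_p[\zeta]$, where $\zeta$ is a primitive $p$-th root of unity. This is a discrete valuation ring with uniformizer $\pi=\zeta-1$. Let $\kappa$ be the $p$-adic cyclotomic character. For an integer $i$, define $M$ to be the free $\Lambda$-module of rank one on which $g\in G_S$ acts by $\zeta^{c(g)}\kappa(g)^i$. It sits in an exact sequence
\[
0\to M\to\bZ_p[\Gal(L/E)](i)\to\bZ_p(i)\to0,
\]
so its cohomology is that of the fiber of the transfer from $L$ to $E$. Here and below, cohomology with coefficients in a finitely generated $\bZ_p$-module means the inverse limit of cohomology modulo $p^\nu$.

The dual module $W=\Hom(M,\mu_{p^\infty})$ is isomorphic to $\Lambda[1/p]/\Lambda$, with $g$ acting by
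\[
\psi(g)=\zeta^{-c(g)}\kappa(g)^{1-i}.
\]
Since $E$ contains the $2p$-th roots of unity, $\kappa(g)\equiv1$ modulo $2p$. Also $2p\in\pi^2\Lambda$ for every prime $p$. It follows that
\begin{equation}\label{eq:psi}
\psi(g)\equiv1-c(g)\pi\pmod{\pi^2}.
\end{equation}
In particular the bottom layer $W[\pi]$ is the trivial module $\bF_p$, and the first two layers do not depend on $i$.

\begin{lemma}\label{l:layer}
Let $G$ be either $G_S$ or the absolute Galois group of $E_w$ for some $w\in S-\{v\}$. Then the sequence
\[
0\to\bF_p\cdot c|_G\to H^1(G,\bF_p)\to H^1(G,W)[\pi]\to0
\]
is exact.
\end{lemma}

\begin{proof}
We use the long exact sequence associated to
\[
0\to W[\pi]\to W\xrightarrow{\pi}W\to0.
\]
By Proposition~\ref{p:kummer}(2) there is a $g\in G$ with $c(g)\neq0$. For this $g$, Equation~\ref{eq:psi} shows that $\psi(g)-1$ is a uniformizer of $\Lambda$. Hence $W^G=W[\pi]$, which is generated by $\pi^{-1}$. The connecting homomorphism takes $\pi^{-1}$ to the cocycle
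\[
g\mapsto(\psi(g)-1)\pi^{-2}=-c(g)\pi^{-1},
\]
and the lemma follows.
\end{proof}

\begin{proposition}\label{p:selmer}
The map
\[
H^1(G_S,W)\to\bigoplus_{w\in S-\{v\}}H^1(E_w,W)
\]
is injective.
\end{proposition}

\begin{proof}
Every element of the kernel is killed by a power of $\pi$, so it is enough to consider an element $y$ of the kernel with $\pi y=0$. By Lemma~\ref{l:layer} for $G_S$, we can lift $y$ to a class $a\in H^1(G_S,\bF_p)$. By the same lemma for $E_w$, the restriction of $a$ to each $w\in S-\{v\}$ is a multiple of the restriction of $c$. Translating through Equation~\ref{eq:kummer}, Proposition~\ref{p:kummer}(3) shows that $a$ is a multiple of $c$. Hence $y=0$.
\end{proof}

This is all that is needed for the surjectivity statement in cohomology.

\begin{theorem}\label{t:galois}
For every integer $i$, the restriction map
\[
H^1(L,\bZ_p(i))\to H^1(F,\bZ_p(i))
\]
is surjective.
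\end{theorem}

\begin{proof}
We first show that $H^1(G_S,M)\to H^1(F,M)$ is surjective. Write $(-)^\vee$ for the Pontryagin dual. Apply the Poitou--Tate sequence \cite[8.6.10]{NSW} to the finite modules $W[p^\nu]$, whose Cartier duals are the $M/p^\nu$. All the groups involved are finite, and the complex places contribute nothing. Passing to the colimit gives an exact sequence
\[
H^1(G_S,W)\to\bigoplus_{w\in S}H^1(E_w,W)\to H^1(G_S,M)^\vee .
\]
Under local duality $H^1(E_w,W)\cong H^1(E_w,M)^\vee$, the second map is dual to localization.

Suppose $y\in H^1(F,W)$ annihilates the image of $H^1(G_S,M)$. The element of the middle term with component $y$ at $v$ and zero elsewhere then comes from $H^1(G_S,W)$. By Proposition~\ref{p:selmer}, it is zero. So the image of the compact group $H^1(G_S,M)$ has trivial annihilator, and it is all of $H^1(F,M)$.

The absolute Galois group of $L$ acts on $M$ through $\kappa^i$, so over $L$ we have $M\cong\bZ_p(i)^{p-1}$. Since $L\subset F$, the surjection we have just found factors as
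\[
H^1(G_S,M)\to H^1(L,\bZ_p(i))^{p-1}\to H^1(F,\bZ_p(i))^{p-1}.
\]
The second map is a direct sum of copies of the restriction map, which is therefore surjective.
\end{proof}

\section{Completions}\label{s:completion}
For a prime $\ell$ and an abelian group $B$, let $T_\ell B=\Hom(\bZ/\ell^\infty,B)$, a torsion-free group. Let $B\{\ell\}$ be the $\ell$-primary torsion subgroup of $B$. For a spectrum $Z$ there is a natural exact sequence
\begin{equation}\label{eq:completion}
0\to\Ext(\bZ/\ell^\infty,\pi_qZ)\to\pi_q(Z^\wedge_\ell)\to T_\ell\pi_{q-1}Z\to0.
\end{equation}
We record the ways in which we will use it.

\begin{lemma}\label{l:completion}
Let $Z$ be a spectrum and $\ell$ a prime.
\begin{enumerate}
\item If $\pi_q(Z^\wedge_\ell)$ is finite, then $T_\ell\pi_{q-1}Z=0$.
\item If $Z'\to Z$ is surjective on $\pi_q$ after $\ell$-completion and $T_\ell\pi_{q-1}Z'=0$, then $T_\ell\pi_{q-1}Z=0$.
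\item If $T_\ell\pi_{q-1}Z=0$ and $\pi_q(Z/\ell)$ is finite, then $(\pi_{q-1}Z)\{\ell\}$ is finite.
\item Suppose $(\pi_qZ)\{\ell\}$ and $(\pi_{q-1}Z)\{\ell\}$ are finite, and let $N$ be the quotient of $\pi_qZ$ by its torsion subgroup. Then
\[
\pi_q(Z^\wedge_\ell)\cong\lim_\nu\,(\pi_qZ)/\ell^\nu\cong(\pi_qZ)\{\ell\}\oplus\lim_\nu N/\ell^\nu .
\]
The last summand is torsion-free, and its reduction modulo $\ell$ is $N/\ell N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1) and (2) are immediate from Equation~\ref{eq:completion}.

In (3), the elements of $\pi_{q-1}Z$ killed by $\ell$ form a quotient of $\pi_q(Z/\ell)$. So $(\pi_{q-1}Z)\{\ell\}$ is the sum of a finite group and finitely many copies of $\bZ/\ell^\infty$. There are no such copies, as the Tate module is zero.

In (4), the finite pure subgroup $(\pi_qZ)\{\ell\}$ is a direct summand. A complement $B$ has no $\ell$-torsion, so
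\[
\Ext(\bZ/\ell^\infty,B)\cong\lim_\nu B/\ell^\nu\cong\lim_\nu N/\ell^\nu.
\]
Now apply Equation~\ref{eq:completion}.
\end{proof}

Next we recall the $K$-theory of fields with finite coefficients. The following is a standard consequence of the norm residue theorem and the motivic spectral sequence \cite[\S VI.4]{We13}, which has no room for differentials in this case.

\begin{theorem}\label{t:LQ}
Let $k$ be a field of characteristic zero and of $\ell$-cohomological dimension at most $2$. For $i\geq1$ there are isomorphisms
\[
K_{2i-1}(k;\bZ/\ell^\nu)\cong H^1(k,\bZ/\ell^\nu(i))
\]
and exact sequences
\[
0\to H^2(k,\bZ/\ell^\nu(i+1))\to K_{2i}(k;\bZ/\ell^\nu)\to H^0(k,\bZ/\ell^\nu(i))\to0.
\]
These are natural in $k$ and compatible as $\nu$ varies.
\end{theorem}

This applies to totally imaginary number fields and to finite extensions $F$ of $\bQ_p$. It also applies to the field $F^h$ of algebraic numbers in $F$. By Krasner's lemma $F^h$ has the same absolute Galois group as $F$, and hence the same $K$-groups with finite coefficients in positive degrees.

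For $k=F$ or $k=F^h$ all of the groups in Theorem~\ref{t:LQ} are finite, so we can pass to the limit. Local duality and the local Euler characteristic formula \cite[7.2.6, 7.3.1]{NSW} then give
\begin{equation}\label{eq:even}
K_{2i}(k;\bZ_\ell)\cong H^2(F,\bZ_\ell(i+1))\cong\bZ/w_i^{(\ell)}(F)\qquad(i\geq1)
\end{equation}
and
\begin{equation}\label{eq:odd}
K_{2i-1}(k;\bZ_\ell)\cong H^1(F,\bZ_\ell(i))\cong\bZ_\ell^{d_\ell}\oplus\bZ/w_i^{(\ell)}(F)\qquad(i\geq2).
\end{equation}
Here $d_p=[F:\bQ_p]$, and $d_\ell=0$ for $\ell\neq p$.

Over a number field the ambiguity described in the introduction does not arise.

\begin{lemma}\label{l:numberfield}
Let $L$ be a number field and $i\geq2$. Then $T_pK_{2i-2}(L)=0$ and $K_{2i-1}(L;\bZ_p)\cong K_{2i-1}(L)\otimes\bZ_p$.
\end{lemma}

\begin{proof}
By theorems of Quillen and Borel, $K_q(\cO_L)$ is finitely generated, and it is finite for $q>0$ even \cite[Chapter IV]{We13}. The $K$-groups of the finite residue fields $k_w$ are finite in positive degrees and zero in positive even degrees. The localization sequence therefore shows that $K_{2i-1}(L)$ is finitely generated, and that
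\[
K_{2i-2}(L)\to\bigoplus_wK_{2i-3}(k_w)
\]
has finite kernel. A homomorphism from $\bZ/p^\infty$ to a direct sum of finite groups is zero, so $T_pK_{2i-2}(L)=0$. The second claim follows from Equation~\ref{eq:completion}.
\end{proof}

\section{Calculations for local fields}\label{s:local}
We can now assemble the proofs of the first two theorems.

\begin{proof}[Proof of Theorem~\ref{t:global}]
Let $L$ be the totally imaginary field constructed in \S\ref{s:relative}. By the Milnor sequence, $K_{2i-1}(L;\bZ_p)$ surjects onto
\[
\lim_\nu K_{2i-1}(L;\bZ/p^\nu)\cong H^1(L,\bZ_p(i)).
\]
This group surjects onto $H^1(F,\bZ_p(i))\cong K_{2i-1}(F;\bZ_p)$ by Theorem~\ref{t:galois}. By the naturality in Theorem~\ref{t:LQ}, the composite is the map induced by $L\subset F$. Lemma~\ref{l:numberfield} identifies its source with $K_{2i-1}(L)\otimes\bZ_p$.
\end{proof}

\begin{proposition}\label{p:finite}
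Let $F$ be any finite extension of $\bQ_p$, and let $k$ be $F$ or $F^h$. Then $K_q(k)\{\ell\}$ is finite for all $q\geq1$ and all primes $\ell$.
\end{proposition}

\begin{proof}
By Lemma~\ref{l:completion}(3) it suffices to show that $T_\ell K_q(k)=0$. If $q$ is odd, or if $\ell\neq p$, then $K_{q+1}(k;\bZ_\ell)$ is finite by Equations~\ref{eq:even} and \ref{eq:odd}, and Lemma~\ref{l:completion}(1) applies.

This leaves the case $\ell=p$ and $q=2i-2$ with $i\geq2$. Let $F'=F(\mu_{2p})$, and let $k'$ be $F'$ or $(F')^h$ according as $k$ is $F$ or $F^h$. Then $k'/k$ is a finite extension. The field $L$ provided by Theorem~\ref{t:global} for $F'$ lies in $k'$, and
\[
K_{2i-1}(L;\bZ_p)\to K_{2i-1}(k';\bZ_p)\cong K_{2i-1}(F';\bZ_p)
\]
is surjective. By Lemmas~\ref{l:numberfield} and \ref{l:completion}(2), we have $T_pK_{2i-2}(k')=0$.

Restriction to $k'$ followed by transfer is multiplication by $[k':k]$ on $K_{2i-2}(k)$. Hence $[k':k]$ kills the torsion-free group $T_pK_{2i-2}(k)$, and this group is zero.
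\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $q\geq2$, and write $q=2i$ or $q=2i-1$. By Proposition~\ref{p:finite} we can apply Lemma~\ref{l:completion}(4) to $K(F)$ at every prime $\ell$. Comparing with Equations~\ref{eq:even} and \ref{eq:odd}, we find that $K_q(F)\{\ell\}$ is cyclic of order $w_i^{(\ell)}(F)$. Thus the torsion subgroup of $K_q(F)$ is cyclic of order $w_i(F)$. Being finite and pure, it is a direct summand.

Let $N$ be the torsion-free complement. The same comparison shows that $N/\ell N=0$ for all $\ell$ when $q$ is even, and that $N/\ell N$ has dimension $d_\ell$ when $q$ is odd. This proves both parts.
\end{proof}

For $F^h$ the answer contains no unknown summand at all.

\begin{cor}
For $i\geq1$ we have $K_{2i}(F^h)\cong\bZ/w_i(F)$.
\end{cor}

\begin{proof}
The proof of Theorem~\ref{t:main} applies without change to $F^h$. This field is a union of number fields, so $K_{2i}(F^h)$ is a torsion group and the uniquely divisible summand vanishes.
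\end{proof}

\section{Calculations for truncated polynomial algebras}\label{s:truncated}
For any commutative ring $R$, write
\[
R(\Pi)=R[x_1,\ldots,x_n]/(x_1^{a_1},\ldots,x_n^{a_n}),
\]
where $\Pi$ is the pointed monoid of monomials. We assume $n\geq1$ until further notice. The multi-relative term $\widetilde{K}(R(\Pi))$ is the iterated homotopy fiber of the $n$-cube obtained by setting subsets of the variables equal to zero.

We recall its description from \cite[\S4]{AGHL}, which builds on \cite{HeMa97b}. By the theorem of Dundas, Goodwillie and McCarthy \cite{DGM},
\[
\widetilde{K}(R(\Pi))\simeq\TC\big(\THH(R)\sma\widetilde{B}^{cy}(\Pi)\big).
\]
The space $\widetilde{B}^{cy}(\Pi)$ is a wedge of $S^1$-spaces $B[u]$, indexed by the multidegrees $u=(u_1,\ldots,u_n)$ with all $u_j\geq1$. The summand $B[u]$ is the iterated homotopy cofiber of an $n$-cube, each of whose vertices is either a point or a space
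\[
S^1/C_{s_1+}\sma\cdots\sma S^1/C_{s_n+}\sma S^\lambda,\qquad\dim_{\mathbb{C}}\lambda=\sum_{j=1}^n\left\lfloor\frac{u_j-1}{a_j}\right\rfloor .
\]
Here $s_j$ is $u_j$ or $u_j/a_j$, and $\lambda$ is a complex representation of $S^1$.

Let $B_m$ be the wedge of the $B[u]$ with $u_1+\cdots+u_n=m$. The description above has two consequences. First, $B_m$ is built from finitely many cells $S^1/C_{g+}\sma S^e$. Second, its connectivity tends to infinity with $m$.

The next proposition is the form in which we use this. Weight filtrations of this kind are standard; compare \cite{Sp20} and \cite[Appendix A]{AMMN}.

\begin{proposition}\label{p:tower}
The spectrum $\widetilde{K}(R(\Pi))$ is the limit of a tower, natural in $R$, whose layers are
\[
\Sigma\big(\THH(R)\sma B_m\big)_{hS^1},\qquad m\geq1.
\]
Only finitely many layers contribute in each degree.
\end{proposition}

\begin{proof}
Let $X_m=\THH(R)\sma B_m$ and $X=\bigvee_mX_m$. For a connective cyclotomic spectrum $Z$ we have the formula \cite[Corollary 1.5]{NiSc18}
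\[
\TC(Z)\simeq\hofib\big(\varphi-\mathrm{can}:Z^{hS^1}\to(Z^{tS^1})^\wedge\big),
\]
in which the completion is profinite.

The Frobenius at a prime $\ell$ takes $X_m$ to $X_{\ell m}^{tC_\ell}$. So the quotients $X_{\leq m}=X/\bigvee_{m'>m}X_{m'}$ form a tower of cyclotomic spectra in the sense of \cite{NiSc18}. Its layers are the $X_m$ with zero Frobenius. The connectivity of $X\to X_{\leq m}$ tends to infinity, so homotopy orbits, homotopy fixed points and the Tate construction all commute with the limit. Hence $\TC(X)\simeq\lim_m\TC(X_{\leq m})$.

To identify the layers, note that $X_m^{tS^1}$ is built from finitely many suspensions of spectra $\THH(R)^{tC_g}$. Each of these is the limit of the spectra $(\tau_{\leq e}\THH(R))^{tC_g}$, whose homotopy groups are killed by a power of $g$. Thus $X_m^{tS^1}$ is already profinitely complete, and the $m$-th layer is
\[
\hofib\big(\mathrm{can}:X_m^{hS^1}\to X_m^{tS^1}\big)\simeq\Sigma(X_m)_{hS^1}.
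\]
The connectivity of these spectra tends to infinity with $m$.
\end{proof}

As in \S\ref{s:local}, we now compare with a ring defined over number fields. This time no auxiliary extension is needed.

\begin{proof}[Proof of Theorem~\ref{t:trunc}]
The ring $R[1/p]$ is a product of finite extensions of $\bQ_p$. By Krasner's lemma it has the form $E\otimes\bQ_p$ for a product of number fields $E$. Then $R$ is a subring of finite index in $\cO_E\otimes\bZ_p$. So $R_0=\cO_E\cap R$ is a subring of $\cO_E$, free of rank $d$ over $\bZ$, with $R_0\otimes\bZ_p=R$.

The spectrum $\THH(R_0)$ is connective with finitely generated homotopy groups, because this is true of every smash power of the Eilenberg--Mac~Lane spectrum of $R_0$. By Proposition~\ref{p:tower}, the groups $\widetilde{K}_q(R_0(\Pi))$ are finitely generated.

The map $R_0\to R$ is an equivalence modulo $p$, and hence so is $\THH(R_0)\to\THH(R)$. Using Proposition~\ref{p:tower} again, we see that
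\[
\widetilde{K}(R_0(\Pi))\to\widetilde{K}(A)
\]
is an equivalence modulo $p$, and that its target is $p$-local. Therefore
\[
\widetilde{K}_q(A;\bZ_p)\cong\widetilde{K}_q(R_0(\Pi))\otimes\bZ_p.
\]
By Lemma~\ref{l:completion}(2) and (3), the torsion subgroup of each $\widetilde{K}_q(A)$ is a finite $p$-group. It is then a direct summand. By Lemma~\ref{l:completion}(4), the dimension of $\widetilde{N}_q/p\widetilde{N}_q$ is the rank of $\widetilde{K}_q(R_0(\Pi))$.

It remains to find that rank. The Hochschild homology of the \'etale $\bQ$-algebra $E$ is $E$ in degree zero, so Goodwillie's theorem \cite{Go86} gives
\[
\widetilde{K}_q(R_0(\Pi))\otimes\bQ\cong\widetilde{\HC}_{q-1}(E(\Pi))\cong E\otimes\widetilde{\HC}_{q-1}(\bQ(\Pi))\cong E\otimes\widetilde{K}_q(\bZ(\Pi)).
\]
The Poincar\'e series of $\widetilde{K}_*(\bZ(\Pi))\otimes\bQ$ is computed in \cite[\S6]{AGHL}. It is
\[
\sum_{e\geq1}t^{2e-1}(1+t)^{n-1}\binom{n+e-2}{n-1}\prod_{j=1}^n(a_j-1)=\frac{t(1+t)^{n-1}}{(1-t^2)^n}\prod_{j=1}^n(a_j-1),
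\]
and multiplying by $\dim_\bQ E=d$ gives the formula in the theorem.
\end{proof}

Finally we combine the two calculations, and we allow $n=0$ again.

\begin{proof}[Proof of Theorem~\ref{t:gersten}]
Setting a variable equal to zero is an idempotent endomorphism of $A$, and these $n$ endomorphisms commute. They split $K_q(A)$ as
\[
K_q(R)\oplus\bigoplus_{\varnothing\neq I\subset\{1,\ldots,n\}}\widetilde{K}_q(A_I),
\]
where $A_I$ is the truncated polynomial algebra on the variables indexed by $I$. There is a compatible splitting of $K_q(A[1/p])$. We claim that each summand has finite torsion subgroup, and that the kernel of its map to $K_q(A[1/p])$ is torsion.

For $\widetilde{K}_q(A_I)$, the first claim is part of Theorem~\ref{t:trunc}. The second follows from Proposition~\ref{p:tower}, since $\THH(R)\to\THH(R[1/p])$ is a rational equivalence.

For $K_q(R)$, let $R'$ be the normalization of $R$. Morrow \cite{Mo14} shows that $K_q(R)\to K_q(R')$ has finite kernel for $q\geq1$. The residue fields of $R'$ are finite, so by localization $K_q(R')\to K_q(R[1/p])$ also has finite kernel. The ring $R[1/p]$ is a finite product of finite extensions of $\bQ_p$. Hence $K_q(R[1/p])$ has finite torsion subgroup, by Theorem~\ref{t:main} if $q\geq2$ and by inspection if $q=1$. Both claims follow.

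Thus $K_q(A)$ has finite torsion subgroup for $q\geq1$, and $K_0(A)$ is free. Next we use continuity: for every prime $\ell$, the map
\[
K(A)\to\lim_rK(A/p^r)
\]
is an equivalence after $\ell$-completion. For $\ell\neq p$ this is Gabber's rigidity theorem \cite{Ga92}. For $\ell=p$ it is due to Hesselholt and Madsen \cite[Theorem C]{HeMa97}; see also \cite{CMM}. The $K$-groups of the finite rings $A/p^r$ are finite in positive degrees \cite[Chapter IV]{We13}, so there are no $\lim^1$ terms. Taking the product over $\ell$ and using Lemma~\ref{l:completion}(4), we obtain
\[
\lim_rK_q(A/p^r)\cong\prod_\ell\lim_\nu K_q(A)/\ell^\nu .
\]

A homomorphism from the right-hand side to a finite group of exponent $m$ factors through $K_q(A)/m$. Therefore $K_q(A)$ and $\lim_rK_q(A/p^r)$ have the same image in each $K_q(A/p^r)$. This is the density statement.

By Lemma~\ref{l:completion}(4), the torsion subgroup of $K_q(A)$ injects into the right-hand side. Being finite, it injects into $K_q(A/p^r)$ for all sufficiently large $r$. This subgroup contains the kernel of $K_q(A)\to K_q(A[1/p])$, which completes the proof.
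\end{proof}

\end{document}
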